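\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Lh}{\overline{L}}
\newcommand{\Mh}{\overline{M}}
\newcommand{\pc}{p_{\mathrm{c}}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\esssup}{ess\,sup}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Threshold Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

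\title{The Smoothness Threshold of Nonlinear Homogenisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many derivatives of a smooth, uniformly convex Lagrangian survive homogenisation in a stationary ergodic medium. In the plane, for Hessians between $1/K$ and $K$, the homogenised Lagrangian belongs to the H\"older--Zygmund class of order $2K/(K-1)$. This is optimal: there is a medium, smooth in all variables, whose homogenised Lagrangian has higher regularity on no open set. In arbitrary dimension, the threshold equals the critical integrability exponent of linear correctors, and the same threshold applies to homogenised minimisers. Hence the smoothness theorem of Armstrong, Ferguson and Kuusi for media with finite range of dependence does not extend to ergodic media. We also show that no algebraic rate of mixing restores it.
\end{abstract}

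\maketitle

\section{Introduction}\label{sec:intro}

When Hilbert addressed the Paris congress in 1900, he had time for only ten of his problems. One of those he kept was the nineteenth, which asks whether regular variational problems have regular solutions. In the scalar case, De Giorgi and Nash answered it in the affirmative. On large scales, however, a heterogeneous material is governed by its homogenised Lagrangian. Before their theorem can give smoothness, one has to know that homogenisation has left the problem regular.

The outcome of this article can be summarised as follows.

\begin{mtheorem}
The number of derivatives of a Lagrangian that are guaranteed to survive homogenisation equals the number of moments that are guaranteed for the gradients of linear correctors with the same ellipticity.
\end{mtheorem}

To turn this into a precise statement, we fix $d\geq2$ and $K>1$. Let $(\Omega,\Prob)$ be a probability space with a measurable, measure preserving and ergodic action $(\tau_x)_{x\in\R^d}$. A function on $\Omega$ is identified with the stationary field obtained by evaluating it at $\tau_x\omega$. Periodic fields correspond to $\Omega=\R^d/\ell\Z^d$. For a measurable $L\colon\Omega\times\R^d\to\R$ we write $D$ for derivatives in the second variable $\xi$, and set
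\[
 [L]_{\alpha,j}\coloneqq\esssup_{\omega}\sup_{\xi}\,(1+|\xi|)^{-\max\{2-j,0\}}\,|\partial_x^\alpha D^jL| .
\]
We call $L$ a \textbf{medium} if it is $C^\infty$ in $\xi$, if $[L]_{0,j}<\infty$ for all $j\geq0$, and if
\begin{equation}\label{eq:ell}
 K^{-1}\leq D^2L\leq K .
\end{equation}
No regularity in $x$ is required. A medium is \textbf{smooth} if, in addition, its realisations are $C^\infty$ in $(x,\xi)$ and all $[L]_{\alpha,j}$ are finite.

Let $V\subseteq L^2(\Omega)^d$ be the closed subspace of fields with mean zero and curl-free realisations. Then $V^\perp$ consists of the fields with divergence-free realisations, see \cite[Chapter~7]{JKO94}. The \textbf{homogenised Lagrangian} is
\begin{equation}\label{eq:cell}
 \Lh(\xi)\coloneqq\min_{v\in V}\E\,L(\cdot,\xi+v).
\end{equation}
It is the integrand of the almost sure $\Gamma$-limit of $\int L(x/\varepsilon,\nabla u)\,\mathrm{d}x$, see \cite{DM86} and \cite[Chapter~15]{JKO94}. It inherits \eqref{eq:ell} and is therefore of class $C^{1,1}$.

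Further regularity is more delicate. Armstrong, Ferguson and Kuusi observed in \cite{AFK21} that deterministic elliptic estimates give $\Lh\in C^{2,\beta}$ for some small $\beta>0$. In \cite{AFK20}, as part of their solution of Hilbert's problem for homogenisation, they proved that $\Lh\in C^\infty$ for smooth media with a finite range of dependence. Their proof rests on quantitative homogenisation of a hierarchy of linearised equations; see \cite{FN21} for related estimates. For media that are merely ergodic, they explain in \cite[Section~1.3]{AFK20} that the natural formula for $D^3\Lh$ should not be expected to hold, since it calls for fourth moments of the linearised correctors. The regularity of the homogenised operator is also singled out as a problem in \cite[Section~8.2]{WXZ20}.

These works leave open whether $\Lh$ can actually fail to be smooth in a smooth ergodic medium, and what its optimal regularity is. We know of no earlier counterexample in this class, and of no general result beyond $C^{2,\beta}$. For \emph{discontinuous} media, it is known in the physics literature that field singularities at corners and tips can make weakly nonlinear effective coefficients diverge, see \cite{KS99} and the references there.

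For $s>0$ we write $\Lip^s\coloneqq C^{k,s-k}$, where $k$ is the largest integer strictly below $s$. Thus $\Lip^3=C^{2,1}$. Moreover, $\Delta_hf(\xi)\coloneqq f(\xi+h)-f(\xi)$ and
\[
 p_K\coloneqq\frac{2K}{K-1}.
\]
In the plane our answer is explicit and includes the endpoint.

\begin{theorem}\label{thm:plane}
Let $d=2$.
\begin{enumerate}
\item[(i)] For every medium there is $C$ such that, with $m=\lfloor p_K\rfloor+1$,
\[
 |\Delta_h^m\Lh(\xi)|\leq C|h|^{p_K}\qquad(\xi,h\in\R^2).
\]
In particular, $\Lh\in\Lip^s_{\mathrm{loc}}$ for all $s<p_K$, and also for $s=p_K$ if $p_K\notin\N$.
\item[(ii)] There is a smooth medium such that, on every ball $B$, we have $\Lh\notin\Lip^s(B)$ for all $s>p_K$, and also for $s=p_K$ if $p_K\in\N$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:Ck}
Let $d=2$ and let $k\geq3$ be an integer. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Lh\in C^k(\R^2)$ for every medium;
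\item[(ii)] for every smooth medium, $\Lh$ is $C^k$ on some ball;
\item[(iii)] $K<k/(k-2)$.
\end{enumerate}
\end{corollary}

For instance, three continuous derivatives are guaranteed exactly when the ellipticity ratio $K^2$ is less than $9$. Fourth moments of linear correctors can be infinite already at ratio $4$.

Theorem~\ref{thm:plane} is the planar case of Theorem~\ref{thm:main}, which holds in all dimensions. To describe it, call a measurable symmetric matrix field $a$ on $\Omega$ with $K^{-1}\leq a\leq K$ a \textbf{conductivity}. Let $P_a\xi$ be the unique element of $\xi+V$ with $aP_a\xi\in V^\perp$. An exponent $p>2$ is \textbf{admissible} if there is $C$ such that
\begin{equation}\label{eq:adm}
 \Prob(|P_a\xi|>\lambda)\leq C(|\xi|/\lambda)^p\qquad(\xi\in\R^d,\ \lambda>0)
\end{equation}
for all \emph{periodic} conductivities. Let $\pc=\pc(d,K)$ be the supremum of the admissible exponents. Threshold exponents of this kind go back to Meyers \cite{Me63} and Milton \cite{Mi86}. We prove that $\Lh\in\Lip^s_{\mathrm{loc}}$ always holds for $s<\pc$, and that in one smooth medium it fails on every ball for every $s>\pc$. The consequence for Hilbert's problem is the following.

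\begin{corollary}\label{cor:hilbert}
Let $d\geq2$. For every medium, all $H^1_{\mathrm{loc}}$-solutions of $\dive D\Lh(\nabla u)=0$ belong to $\Lip^s_{\mathrm{loc}}$ for every $s<\pc$. There are a smooth medium and a solution in the unit ball that belongs to $\Lip^s_{\mathrm{loc}}$ for no $s>\pc$.
\end{corollary}

We always have $2<\pc\leq p_K$, and $\pc$ is of order $1/(K-1)$ as $K\to1$. We do not compute $\pc$ for $d\geq3$. This is a question about linear equations, for which the expected exponent is again $p_K$, see \cite{IS01,Pe26}.

Finally, we show in Theorem~\ref{thm:mixing} that the finite range of dependence in \cite{AFK20} cannot be relaxed to mixing at an algebraic rate, however fast.

The next section collects the required facts on linear correctors. In Section~\ref{sec:reg} we convert integrability into smoothness by a finite difference argument that needs no higher-order correctors. Section~\ref{sec:loss} contains the counterexample, the general theorem and the proofs of the statements above. Mixing media are treated in Section~\ref{sec:mix}, and we conclude in Section~\ref{sec:con}.

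\section{A Weak Type Estimate for Differences of Correctors}\label{sec:weak}

We suppress $\omega$ in the notation, and $\|\cdot\|_q$ is the norm of $L^q(\Omega)$. For a medium $L$, let $P(\xi)\in\xi+V$ be the minimising field in \eqref{eq:cell}. It is characterised by $DL(P(\xi))\in V^\perp$, and $D\Lh(\xi)=\E\,DL(P(\xi))$. If $L'$ is a second medium on $\Omega$, testing both equations with $P'(\xi)-P(\xi)$ gives
\begin{equation}\label{eq:stab}
 \|P'(\xi)-P(\xi)\|_2+|D\overline{L'}(\xi)-D\Lh(\xi)|\leq C(K)\,\|DL'(P(\xi))-DL(P(\xi))\|_2 .
\end{equation}
In particular, $P_{a_n}\xi\to P_a\xi$ in $L^2$ whenever conductivities $a_n$ converge to $a$ almost everywhere. We write $\overline a\xi\coloneqq\E\,aP_a\xi$.

The following radial inclusions are variants of those of Meyers \cite{Me63} and Schulgasser \cite{Sc83}.

\begin{example}\label{ex:radial}
(a) Let $\gamma\colon(0,\infty)\to[1/K,1]$ be measurable with $\gamma=1$ on $[R,\infty)$. With $r=|x|$ and $\nu=x/r$, put
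\begin{gather*}
 a\coloneqq\frac1{\gamma(r)}\,\nu\otimes\nu+\frac{d-2+\gamma(r)}{d-1}\,(I-\nu\otimes\nu),\\
 f(r)\coloneqq R\exp\Bigl(-\int_r^R\gamma(t)\,\frac{\mathrm{d}t}{t}\Bigr),\qquad u(x)\coloneqq f(r)\,\xi\cdot\nu .
\end{gather*}
Then $K^{-1}\leq a\leq K$. Outside $B_R$ we have $a=I$ and $u=\xi\cdot x$. Since $f'=\gamma f/r$,
\begin{equation}\label{eq:radial}
 K^{-1}|\xi|\,f(r)/r\leq|\nabla u|\leq|\xi|\,f(r)/r ,
\end{equation}
and so $u\in H^1_{\mathrm{loc}}$. Moreover, $(r^{d-1}\gamma^{-1}f')'=(d-2+\gamma)r^{d-3}f$. This means that $\dive a\nabla u=0$ away from the origin, and hence in $\R^d$, because a point has zero capacity.

(b) Take $d=2$, $R=1/2$ and $\gamma=K^{-1}+\kappa$ on $(0,1/2)$, where $0\leq\kappa<1-K^{-1}$. Repeat the disc $\Z^2$-periodically. For $d\geq3$, extend the matrix by an identity block and let it be independent of $x_3,\dots,x_d$. We obtain a periodic conductivity $a_\kappa$ with eigenvalues in $[\gamma,1/\gamma]$, and $|P_{a_\kappa}e_1|\geq K^{-1}(2r)^{\gamma-1}$ in the inclusion. The choice $\kappa=0$ shows $\pc\leq p_K$. For $\kappa>0$ we have $p_K(\gamma-1)=-2+p_K\kappa$, whence
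\begin{equation}\label{eq:kappa}
 \E|P_{a_\kappa}e_1|^{p_K}\geq c(K)/\kappa .
\end{equation}
\end{example}

The next lemma is known. Part (i) is Meyers' estimate, and part (ii) is the application of Astala's theorem \cite{As94} due to Leonetti and Nesi \cite{LN97}. We include the arguments since we need constants that are uniform in $a$.

\begin{lemma}\label{lem:pc}
\begin{enumerate}
\item[(i)] We have $2<\pc\leq p_K$ and $\pc\geq c(d)/(K-1)$.
\item[(ii)] If $d=2$, then $p_K$ is admissible. In particular, $\pc=p_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\Pi$ be the orthogonal projection onto $V$ on the torus. Then
\[
 P_a\xi=\xi+\Pi\Bigl(I-\frac{2a}{K+K^{-1}}\Bigr)P_a\xi ,
\]
and the matrix in brackets has norm at most $(K^2-1)/(K^2+1)<\min\{1,K-1\}$. The norm of $\Pi$ on $L^p$, $p\geq2$, is at most $C(d)p$ and tends to $1$ as $p\to2$. A Neumann series gives both lower bounds. The upper bound is in Example~\ref{ex:radial}(b).

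(ii) Let $\xi\neq0$ and $\nabla u=P_a\xi$. Let $\nabla v$ be the rotation of $aP_a\xi$ by $\pi/2$. The map $F=u+\mathrm{i}v$ has Jacobian $aP_a\xi\cdot P_a\xi$, and it is $K$-quasiregular because $I+a^2\leq(K+K^{-1})a$. It differs by a periodic function from a real linear map with determinant $\overline a\xi\cdot\xi>0$. Hence it is proper of degree one, and thus a $K$-quasiconformal homeomorphism of $\C$. For such maps, the area distortion theorem \cite[Theorem~13.1.5]{AIM09} states that
\[
 |F(E)|\leq C(K)\,|F(B)|\,(|E|/|B|)^{1/K}
\]
for all discs $B$ and measurable $E\subseteq B$. Let $B$ circumscribe the unit cell, and let $E$ be the part of the cell where $|P_a\xi|>\lambda$. Then $|F(B)|\leq C|\xi|^2$, and so $\lambda^2|E|\leq C|\xi|^2|E|^{1/K}$. This is \eqref{eq:adm} with $p=p_K$.
\end{proof}

For a medium $L$ and $p>2$, consider the following weak type condition.
\begin{enumerate}
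\item[\textbf{(wt)}] There is $A$ such that $\Prob(|P(\xi)-P(\eta)|>\lambda)\leq A(|\xi-\eta|/\lambda)^p$ for all $\xi,\eta\in\R^d$ and $\lambda>0$.
\end{enumerate}

\begin{theorem}\label{thm:wt}
If $p$ is admissible, then every medium satisfies \textup{(wt)}, with $A=A(d,K,p)$.
\end{theorem}

\begin{proof}
We have $P(\xi)-P(\eta)=P_a(\xi-\eta)$ for the conductivity
\[
 a=\int_0^1D^2L\bigl(tP(\xi)+(1-t)P(\eta)\bigr)\,\mathrm{d}t .
\]
It therefore suffices to extend \eqref{eq:adm} to stationary conductivities. We use periodisation, as in \cite{BP04}.

Fix $\xi$ and a typical $\omega$. On $Y=(0,1)^d$, let $a_R$, $\xi+\nabla\phi_R$ and $J_R$ be the fields $a$, $P_a\xi$ and $aP_a\xi$ evaluated at $\tau_{Rx}\omega$, where $\int_Y\phi_R=0$. By the ergodic theorem, $\phi_R\rightharpoonup0$ in $H^1(Y)$ and $J_R\rightharpoonup\overline a\xi$ in $L^2(Y)^d$ as $R\to\infty$. Moreover, $|\nabla\phi_R|^2$ and $|J_R|^2$ converge weakly in $L^1(Y)$ to constants.

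Let $\psi_R$ be the $Y$-periodic corrector of $a_R$ with slope $\xi$ and mean zero. Then $z_R\coloneqq\psi_R-\phi_R$ is bounded in $H^1(Y)$. For $\chi\in C_c^\infty(Y)$, the equation for $\psi_R$ and $\dive J_R=0$ give
\begin{align*}
 \int_Ya_R\nabla z_R\cdot\nabla z_R
 ={}&-\int_Ya_R(\xi+\nabla\psi_R)\cdot\nabla\bigl((1-\chi)\phi_R\bigr)
 -\int_Y(1-\chi)(J_R-\overline a\xi)\cdot\nabla z_R\\
 &+\int_Yz_R\,(J_R-\overline a\xi)\cdot\nabla\chi+\int_Y\overline a\xi\cdot\nabla\phi_R .
\end{align*}
The second line tends to zero, by Rellich's theorem. The upper limit of the first line is at most $C\|1-\chi\|_{L^2(Y)}$. As $\chi$ is arbitrary, $\nabla z_R\to0$ in $L^2(Y)^d$. By the ergodic theorem once more,
\[
 \Prob(|P_a\xi|>2\lambda)=\lim_{R\to\infty}|\{|\xi+\nabla\phi_R|>2\lambda\}|
 \leq\limsup_{R\to\infty}|\{|\xi+\nabla\psi_R|>\lambda\}| ,
\]
and \eqref{eq:adm} applies to the right-hand side.
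\end{proof}

\section{Regularity of $\Lh$}\label{sec:reg}

For a map $f$ from $\R^d$ to a normed space, put
\[
 \Theta_n(f,r)\coloneqq\sup\{\|\Delta_h^nf(\xi)\|:\xi\in\R^d,\ |h|\leq r\},\qquad
 |f|_{n,s,\varepsilon}\coloneqq\sup_{r>0}\frac{\Theta_n(f,r)}{\max\{r,\varepsilon\}^s}.
\]
The parameter $\varepsilon>0$ serves to make the supremum finite a priori. We need a form of Marchaud's classical inequality.

\begin{lemma}\label{lem:marchaud}
Let $n\geq m>s>0$ with $m,n\in\N$, and assume $|f|_{m,s,\varepsilon}<\infty$. Then $|f|_{m,s,\varepsilon}\leq C(m,n,s)\,|f|_{n,s,\varepsilon}$.
\end{lemma}

\begin{proof}
Let $T$ be the shift by $h$. Then
\[
 \Delta_{2h}^k-2^k\Delta_h^k=\sum_{j=1}^k\binom kj(T^j-1)\Delta_h^k=\sum_{j=1}^k\binom kj\sum_{i=0}^{j-1}T^i\Delta_h^{k+1}.
\]
Hence $\Theta_k(f,r)\leq2^{-k}\Theta_k(f,2r)+\frac k2\Theta_{k+1}(f,r)$, and so
\[
 |f|_{k,s,\varepsilon}\leq2^{s-k}|f|_{k,s,\varepsilon}+\tfrac k2|f|_{k+1,s,\varepsilon}.
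\]
For $k=m,\dots,n-1$, the first term on the right is finite and can be absorbed.
\end{proof}

The following theorem is the positive half of the Threshold Theorem. We first show that $P$ has $p/2$ derivatives with values in $L^2$. As in the $2n+1$ rule of perturbation theory, minimality then doubles the order for the energy.

\begin{theorem}\label{thm:reg}
Let $L$ be a medium satisfying \textup{(wt)} for some $p>2$, and let $m=\lfloor p\rfloor+1$. Then, for all $\xi,h\in\R^d$,
\[
 \|\Delta_h^mP(\xi)\|_2\leq C|h|^{p/2}\qquad\text{and}\qquad|\Delta_h^m\Lh(\xi)|\leq C|h|^p .
\]
The constant depends only on $d$, $K$, $p$, $A$ and $[L]_{0,j}$ for $3\leq j\leq m$.
\end{theorem}

\begin{proof}
Put $n=m^2$ and $\sigma_j=(-1)^{n-j}\binom nj$. Then $\sum_{j=0}^n\sigma_j\pi(j)=0$ for every polynomial $\pi$ of degree less than $n$. Fix $\xi$ and $|h|\leq r$, and define
\[
 w_j\coloneqq P(\xi+jh)-P(\xi)\quad(0\leq j\leq n),\qquad
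 q(t)\coloneqq\sum_{k=1}^{m-1}\binom tk\Delta_h^kP(\xi).
\]
By Newton's formula, $w_j-q(j)=\sum_{k=m}^j\binom jk\Delta_h^kP(\xi)$. Since $\Delta_h^kP(\xi)\in V$ for $k\geq2$,
\begin{equation}\label{eq:newton}
 w_j-q(j)\in V\qquad\text{and}\qquad\|w_j-q(j)\|_2\leq C\,\Theta_m(P,r).
\end{equation}
Let $g\coloneqq\max_{0\leq j\leq n}(|w_j|+|q(j)|)$. Each $q(j)$ is a fixed linear combination of $w_1,\dots,w_{m-1}$, so (wt) gives $\Prob(g>\lambda)\leq C(r/\lambda)^p$. As $2<p<m$, integration in $\lambda$ yields
\begin{equation}\label{eq:tails}
 \E\,g^2\one_{\{g>\delta\}}\leq C\delta^{2-p}r^p\quad(0<\delta\leq1),\qquad
 \E\,g^m\one_{\{g\leq1\}}\leq Cr^p .
\end{equation}

We first estimate $P$. Put $a\coloneqq D^2L(P(\xi))$ and
\[
 G(z)\coloneqq DL(P(\xi)+z)-DL(P(\xi))-az .
\]
Then $aw_j+G(w_j)\in V^\perp$. We multiply by $\sigma_j$, sum over $j$, and test with $\sum_j\sigma_jw_j=\Delta_h^nP(\xi)\in V$. This gives
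\begin{equation}\label{eq:test}
 \|\Delta_h^nP(\xi)\|_2\leq K\Bigl\|\sum_{j=0}^n\sigma_jG(w_j)\Bigr\|_2 .
\end{equation}
On $\{g>\delta\}$ we use $|G(w_j)|\leq2Kg$. On $\{g\leq\delta\}$ we have
\[
 |G(w_j)-G(q(j))|\leq C\delta\,|w_j-q(j)|,
\]
because $DG(0)=0$ and $D^2G$ is bounded. Furthermore, $G(z)$ differs by at most $C|z|^{m-1}$ from its Taylor polynomial of degree $m-2$ at $0$. Composed with $q$, this is a polynomial in $t$ of degree less than $n$. Hence $|\sum_j\sigma_jG(q(j))|\leq Cg^{m-1}$. Since $2(m-1)\geq m$, we deduce from \eqref{eq:newton}--\eqref{eq:test} that
\[
 \Theta_n(P,r)\leq C\delta\,\Theta_m(P,r)+C\delta^{1-p/2}r^{p/2}\qquad(r>0),
\]
with $C$ independent of $\delta$.

The map $P$ is Lipschitz into $L^2$ and $p/2>1$, so $|P|_{m,p/2,\varepsilon}<\infty$. Lemma~\ref{lem:marchaud} now gives
\[
 |P|_{m,p/2,\varepsilon}\leq C\delta\,|P|_{m,p/2,\varepsilon}+C\delta^{1-p/2}.
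\]
We fix $\delta$ with $C\delta\leq1/2$ and let $\varepsilon\to0$. This proves $\Theta_m(P,r)\leq Cr^{p/2}$.

We turn to the energy. By \eqref{eq:newton}, the field $P(\xi)+q(j)$ differs from the minimiser $P(\xi+jh)$ by an element of $V$. Therefore
\[
 0\leq\E\,L(P(\xi)+q(j))-\Lh(\xi+jh)\leq\tfrac K2\|w_j-q(j)\|_2^2\leq Cr^p .
\]
Expand $L$ at $P(\xi)$ to degree $m-1$ on $\{g\leq1\}$, and to degree one on $\{g>1\}$. In both cases the Taylor polynomial, composed with $q$, has degree less than $n$. Thus
\[
 \Bigl|\sum_{j=0}^n\sigma_jL(P(\xi)+q(j))\Bigr|\leq Cg^m\one_{\{g\leq1\}}+Cg^2\one_{\{g>1\}} .
\]
By \eqref{eq:tails}, we obtain $\Theta_n(\Lh,r)\leq Cr^p$. Finally, $\Theta_m(\Lh,r)\leq Cr^2$ by \eqref{eq:ell}, so $|\Lh|_{m,p,\varepsilon}<\infty$. Lemma~\ref{lem:marchaud} and $\varepsilon\to0$ complete the proof.
\end{proof}

\section{Loss of Regularity in Smooth Media}\label{sec:loss}

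We start with a nonlinearity that detects large values of a linear corrector. Choose $\psi\in C^\infty([0,\infty))$ vanishing to infinite order at $0$, with $0<\psi''\leq1$ on $(0,\infty)$, $\psi''\leq1/2$ on $[0,1]$, and $\psi''=1$ on $[2,\infty)$. Put $\Psi(y)\coloneqq\psi(|y|)$. Then $0<D^2\Psi(y)\leq1$ for $y\neq0$, and $D^2\Psi\leq1/2$ on the unit ball. Moreover, $D\Psi(y)-y$ is bounded, and $|D^j\Psi(y)|\leq C_j(1+|y|)^{2-j}$ for all $j$.

\begin{lemma}\label{lem:detect}
Let $a$ be a conductivity and $b$ a symmetric matrix field with $b^2\leq K-a$. Then $M(\xi)\coloneqq\frac12a\xi\cdot\xi+\Psi(b\xi)$ is a medium, and
\[
 c\,\Prob(|bP_a\xi|\geq2)\leq\Mh(\xi)-\tfrac12\overline a\xi\cdot\xi\leq\E\,\Psi(bP_a\xi),
\]
where $c>0$ depends only on $K$ and $\psi$.
\end{lemma}

\begin{proof}
We have $a\leq D^2M\leq a+b^2\leq K$. Since $aP_a\xi\in V^\perp$,
\[
 \Mh(\xi)-\tfrac12\overline a\xi\cdot\xi=\min_{v\in V}\E\bigl[\tfrac12av\cdot v+\Psi(bP_a\xi+bv)\bigr].
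\]
The choice $v=0$ gives the upper bound. Wherever $|bP_a\xi|\geq2$, either $|bv|\geq1$ or $|bP_a\xi+bv|\geq1$. There the integrand is at least $\min\{1/(2K^2),\psi(1)\}$.
\end{proof}

For $s>2$ and a ball $B$, put $\|f\|_{s,B}\coloneqq\|Df\|_{\Lip^{s-1}(B)}\in[0,\infty]$. By the Arzel\`a--Ascoli theorem, this is lower semicontinuous under pointwise convergence of convex $C^1$-functions, and under pointwise convergence of their gradients. The exponents we wish to exclude form the set
\[
 \Sigma\coloneqq(\pc,\infty)\cup(\{p_K\}\cap\N).
\]
Given constants $c_j$, let $\mathcal S$ be the class of smooth periodic media with integer period such that
\[
 L(x,0)=0,\qquad|DL(x,\xi)-K\xi|\leq c_1,\qquad|D^jL(x,\xi)|\leq c_j\quad(j\geq3).
\]
Each $[L]_{0,j}$ is bounded on $\mathcal S$. Let $\mathcal S_0\coloneqq\{L\in\mathcal S:DL(\cdot,0)=0\}$.

\begin{lemma}\label{lem:models}
The constants $c_j$ can be chosen so that $\sup_{M\in\mathcal S_0}\|\Mh\|_{s,B_\rho(0)}=\infty$ for all $s\in\Sigma$ and $\rho>0$.
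\end{lemma}

\begin{proof}
In this proof $a$ is a $C^\infty$, $\Z^d$-periodic conductivity with $a<K$ everywhere, and $b\coloneqq(K-a)^{1/2}$. Then $b$, $b^{-1}$ and $P_a\xi=\xi+\nabla\phi$ are smooth. From $K\Delta\phi=\dive(b^2P_a\xi)$ and the Calder\'on--Zygmund inequality we get
\begin{equation}\label{eq:CZ}
 \|P_a\xi\|_q\leq|\xi|+C(d,K,q)\,\|bP_a\xi\|_q\qquad(1<q<\infty).
\end{equation}
The media constructed below are smooth, since $b$ is invertible. As $|b|\leq\sqrt K$, they lie in $\mathcal S_0$ for constants $c_j$ that do not depend on $a$, $s$ or $\rho$.

First let $s>\pc$, and take $M=\frac12a\xi\cdot\xi+\Psi(b\xi)$. Suppose that $\|\Mh\|_{s,B_\rho(0)}$ is bounded independently of $a$. By Lemma~\ref{lem:detect} and the boundedness of $P_a$, the function $\Mh(\xi)-\frac12\overline a\xi\cdot\xi$ vanishes to infinite order at $0$. By Taylor's theorem, it is at most $C|\xi|^s$ on $B_\rho(0)$, with $C$ independent of $a$. The lower bound in Lemma~\ref{lem:detect} then shows that the fields $bP_a\xi$ with $|\xi|=1$ are uniformly bounded in weak $L^s$.

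Fix $q\in(\pc,s)$. By \eqref{eq:CZ}, $\|P_a\xi\|_q\leq C|\xi|$. Every $\Z^d$-periodic conductivity is an almost everywhere limit of conductivities of the kind considered here. So the bound extends to all of them, by \eqref{eq:stab} and Fatou's lemma. Thus $q$ is admissible, which is a contradiction.

Now let $s=k=p_K\in\N$, so that $k\geq3$. Fix $\chi\in C_c^\infty(B_1(0))$ with $\chi=1$ near $0$. Put
\[
 e\coloneqq bP_ae_1,\qquad\mu\coloneqq\frac{e}{(1+|e|^2)^{1/2}},\qquad\Phi(x,y)\coloneqq\chi(y)\,(\mu(x)\cdot y)^k ,
\]
and, for $0<\delta\leq1$,
\[
 M(x,\xi)\coloneqq\tfrac12a\xi\cdot\xi+\Psi(b\xi)+\delta\,\Phi(x,b\xi).
\]
Since $|\mu|\leq1$, we have $|D^2\Phi(x,y)|\leq C_0|y|$ with $C_0$ independent of $a$. Let $0<\eta<1$. On $\{\eta\leq|y|\leq1\}$ the matrix $D^2\Psi$ is uniformly positive. Hence, for all sufficiently small $\delta$, depending on $\eta$ but not on $a$,
\[
 -C_0\delta\eta\leq D^2\Psi+\delta D^2\Phi\leq1 .
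\]
Fix such a $\delta$ with $\kappa\coloneqq KC_0\delta\eta<1-K^{-1}$. Let $a$ be a mollification of the conductivity $a_\kappa$ from Example~\ref{ex:radial}(b). Then $K^{-1}+\kappa\leq a<K$, so $M$ satisfies \eqref{eq:ell}. If the mollification is fine enough, then \eqref{eq:kappa}, Fatou's lemma and \eqref{eq:CZ} give $\E|e|^k\geq c/\kappa-C$. Consequently,
\begin{equation}\label{eq:large}
 \delta\,\E(\mu\cdot e)^k\geq c/\eta-C ,
\end{equation}
where $c>0$ and $C$ do not depend on $\eta$.

By uniform convexity and $aP_a\xi\in V^\perp$,
\[
 0\leq\E\,M(P_a\xi)-\Mh(\xi)\leq\tfrac K2\|DM(P_a\xi)-aP_a\xi\|_2^2=O(|\xi|^{2k-2})\qquad(\xi\to0).
\]
Since $2k-2\geq k+1$, this yields
\[
 \Mh(te_1)=\tfrac12t^2\,\overline ae_1\cdot e_1+t^k\,\delta\,\E(\mu\cdot e)^k+O(t^{k+1})\qquad(t\downarrow0).
\]
The coefficient of $t^k$ is at most $C(d,k)\|\Mh\|_{k,B_\rho(0)}$. Letting $\eta\to0$ in \eqref{eq:large} proves the claim.
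\end{proof}

We fix these constants $c_j$. Next we insert a small amount of a medium from Lemma~\ref{lem:models} into a given medium, by lamination on a very large scale. Laminates are easiest to handle after dualising in the normal direction only. For $f\in C^{1,1}(\R^d)$ satisfying \eqref{eq:ell}, write $\xi=(\xi_1,\xi_\perp)$ and put
\[
 f^\sharp(\zeta)\coloneqq\min_{t\in\R}\bigl(f(t,\zeta_\perp)-t\zeta_1\bigr),\qquad T_f\xi\coloneqq(\partial_1f(\xi),\xi_\perp).
\]
For quadratic $f$, the blocks of $D^2f^\sharp$ are, up to sign, the Schur complement expressions in the lamination formula of Murat and Tartar, see \cite{Ta09}. The map $T_f$ is a bi-Lipschitz bijection of $\R^d$, with constants depending only on $K$. For $\zeta=T_f\xi$ we have
\begin{equation}\label{eq:sharp}
 Df^\sharp(\zeta)=(-\xi_1,D_\perp f(\xi)),\qquad Df(\xi)=(\zeta_1,D_\perp f^\sharp(\zeta)).
\end{equation}
In particular, $T_f^{-1}\zeta=(-\partial_1f^\sharp(\zeta),\zeta_\perp)$. The inverse function theorem and the chain rule therefore give the following for $s>2$.
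\begin{enumerate}
\item[\textbf{(du)}] A bound on $\|f\|_{s,B_\rho(\xi)}$ implies a bound on $\|f^\sharp\|_{s,B_{\rho'}(\zeta)}$ for some $\rho'>0$, and vice versa. The new radius and bound depend only on the old ones and on $d,K,s,\xi,\zeta$.
\end{enumerate}

\begin{lemma}\label{lem:insert}
Let $L\in\mathcal S$ have period $\ell$. Let $s\in\Sigma$, let $B$ be a ball, and let $N,i\in\N$ and $\varepsilon\in(0,1)$. Then there is $L'\in\mathcal S$, with a period $\ell'\in\{2\ell,3\ell,\dots\}$, such that
\begin{enumerate}
\item[(i)] $L'(x,\cdot)=L(x,\cdot)$ unless $x_1\in[0,\varepsilon\ell']+\ell'\Z$;
\item[(ii)] $[L']_{\alpha,j}\leq[L]_{\alpha,j}+\varepsilon$ whenever $\alpha\neq0$ and $|\alpha|+j\leq i$;
\item[(iii)] $\|\overline{L'}\|_{s,B}>N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\|\Lh\|_{s,B}<\infty$, since otherwise $L'=L$ will do. Let $\xi'$ be the centre of $B$, and put $\zeta\coloneqq T_{\Lh}\xi'$ and $\xi''\coloneqq(\zeta_1/K,\zeta_\perp)$. Fix $\theta\in(0,\varepsilon)$ with $\xi^*\coloneqq(1-\theta)\xi'+\theta\xi''\in B$. For $M_0\in\mathcal S_0$ define
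\[
 M(x,\xi)\coloneqq M_0(x,\xi-\xi'')-M_0(x,-\xi'')+K\xi''\cdot\xi .
\]
Then $M\in\mathcal S$ and $D\Mh(\xi'')=K\xi''$, so $T_{\Mh}\xi''=\zeta$. Consider the laminate energy
\[
 F(\xi)\coloneqq\min\bigl\{(1-\theta)\Lh(t,\xi_\perp)+\theta\Mh(t',\xi_\perp):(1-\theta)t+\theta t'=\xi_1\bigr\}.
\]
It satisfies \eqref{eq:ell}, and
\begin{equation}\label{eq:laminate}
 F^\sharp=(1-\theta)\Lh^\sharp+\theta\Mh^\sharp .
\end{equation}
By \eqref{eq:sharp}, $T_F\xi^*=\zeta$.

Suppose that $\|F\|_{s,B}\leq N$ for every $M_0$. By (du) and \eqref{eq:laminate}, the functions $\Mh^\sharp$ are then uniformly bounded in $\|\cdot\|_{s,B'}$ for a fixed ball $B'$ about $\zeta$. By (du) again, the same holds for $\Mh$ on a fixed ball about $\xi''$. This contradicts Lemma~\ref{lem:models}. We can therefore fix $M_0$ with $\|F\|_{s,B}>N$.

Dilating $M$ in $x$ does not change $\Mh$. So we may assume that $M$ has a period $\ell_*\in\ell\N$, and that $[M]_{\alpha,j}\leq\varepsilon/2$ for the indices in (ii). Let $\ell'$ be a large multiple of $\ell_*$. Choose a smooth $\ell'$-periodic function $\chi\colon\R\to[0,1]$ that vanishes on $[\theta\ell',\ell']$, equals $1$ on $[\sqrt{\ell'},\theta\ell'-\sqrt{\ell'}]$, and satisfies $|\chi^{(k)}|\leq C_k(\ell')^{-k/2}$. Set
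\[
 L'(x,\xi)\coloneqq(1-\chi(x_1))L(x,\xi)+\chi(x_1)M(x,\xi).
\]
Then $L'\in\mathcal S$ and (i) holds. By the product rule, (ii) holds for large $\ell'$. By lower semicontinuity, (iii) follows once we know that $\overline{L'}\to F$ pointwise as $\ell'\to\infty$.

For the upper bound, take the continuous, piecewise affine function whose slopes on the two slabs realise $F(\xi)$. On each slab add the corresponding periodic corrector, cut off within unit distance of the interfaces. The layers in which a cut-off or $\chi$ varies contribute $O((\ell')^{-1/2})$ to the mean energy. Hence $\limsup\overline{L'}(\xi)\leq F(\xi)$.

For the lower bound, rescale the cell to $Y=(0,1)^d$. Along a subsequence realising the lower limit, the mean-zero correctors of $L'$ converge weakly in $H^1(Y)$ to a periodic function $\phi$. We apply the liminf inequality of periodic homogenisation \cite[Chapter~14]{BD98} on compact parts of the two slabs, and use $L'\geq-C$ elsewhere. This gives
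\[
 \liminf\overline{L'}(\xi)\geq\int_{Y\cap\{x_1<\theta\}}\Mh(\xi+\nabla\phi)+\int_{Y\cap\{x_1>\theta\}}\Lh(\xi+\nabla\phi)\geq F(\xi).
\]
The last step is Jensen's inequality: $\nabla\phi$ has mean zero on $Y$, and its mean over each slab is parallel to $e_1$.
\end{proof}

We can now prove the Threshold Theorem in its general form. Part (ii) is a condensation of singularities.

\begin{theorem}\label{thm:main}
Let $d\geq2$ and $K>1$.
\begin{enumerate}
\item[(i)] Let $p$ be admissible and $m=\lfloor p\rfloor+1$. Then every medium satisfies $|\Delta_h^m\Lh(\xi)|\leq C|h|^p$ for all $\xi,h\in\R^d$. In particular, $\Lh\in\Lip^s_{\mathrm{loc}}$ for all $s<\pc$, and also for $s=\pc$ if $\pc$ is admissible and not an integer.
\item[(ii)] There is a smooth medium such that $\Lh\notin\Lip^s(B)$ for every ball $B$ and every $s\in\Sigma$, in particular for every $s>\pc$.
\end{enumerate}
\end{theorem}

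\begin{proof}
(i) The estimate follows from Theorems~\ref{thm:wt} and~\ref{thm:reg}. By the classical description of H\"older spaces through higher differences, see \cite{Kr83}, a continuous function with this estimate lies in $\Lip^s_{\mathrm{loc}}$ for $s<p$, and for $s=p$ if $p\notin\N$.

(ii) It suffices to treat rational $s\in\Sigma$ and balls with rational centre and radius. Let $(s_i,B_i,N_i)_{i\geq1}$ enumerate all triples consisting of such an exponent, such a ball and a natural number. Start from $L_0(\xi)=\frac K2|\xi|^2$. Obtain $L_i\in\mathcal S$, with period $\ell_i$, by applying Lemma~\ref{lem:insert} to $L_{i-1}$ with the data $s_i,B_i,N_i,i$ and a number $\varepsilon_i$ chosen as follows.

Suppose that $L_i$ has been constructed, and let $P_i(\xi)$ be its minimising fields. Lift $L_i$ to any ergodic system having its torus as a factor. This changes neither $\overline{L_i}$ nor the law of $P_i(\xi)$, because $V$ and $V^\perp$ are described by realisations. Let $L$ be a medium on that system with $|DL-K\xi|\leq c_1$, and assume $L=L_i$ outside an event $Z$. By \eqref{eq:stab},
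\[
 \sup_\xi|D\Lh(\xi)-D\overline{L_i}(\xi)|\leq C\,\Prob(Z)^{1/2}.
\]
By lower semicontinuity, there is thus $\delta_i>0$, depending only on $L_i$ and the $i$-th triple, such that
\begin{equation}\label{eq:open}
 \Prob(Z)\leq\delta_i\quad\Longrightarrow\quad\|\Lh\|_{s_i,B_i}>N_i .
\end{equation}
We take $\varepsilon_i\coloneqq2^{-i}\min\{1,\delta_1,\dots,\delta_{i-1}\}$.

Let $\Omega$ be the inverse limit of the tori $\R^d/\ell_i\Z^d$, with its Haar measure. The image of $\R^d$ is dense in this compact abelian group, so the translation action is ergodic. All $L_i$ are media on $\Omega$. The probability that $L_i$ and $L_{i-1}$ differ somewhere in $B_R(0)$ is at most $\varepsilon_i+2R/\ell_i$, and this is summable in $i$. By the Borel--Cantelli lemma, the sequence $(L_i)$ is almost surely eventually constant on each ball.

Let $L$ be its limit. By Lemma~\ref{lem:insert}(ii) and the definition of $\mathcal S$, we have $\sup_i[L_i]_{\alpha,j}<\infty$ for all $\alpha$ and $j$. Hence $L$ is a smooth medium. It differs from $L_i$ with probability at most $\sum_{j>i}\varepsilon_j\leq\delta_i$. By \eqref{eq:open}, $\|\Lh\|_{s_i,B_i}>N_i$ for all $i$, as required.
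\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
By Lemma~\ref{lem:pc}(ii), $\pc=p_K$ and this exponent is admissible. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Ck}]
Condition (iii) says that $p_K>k$, so it implies (i) by Theorem~\ref{thm:plane}(i). Clearly (i) implies (ii). If $p_K\leq k$, the medium of Theorem~\ref{thm:plane}(ii) violates (ii), because $C^k\subseteq\Lip^k_{\mathrm{loc}}$.
\end{proof}

For Corollary~\ref{cor:hilbert}, we show that finitely many solutions detect the regularity of the Lagrangian. The De Giorgi--Nash and Schauder estimates used here can be found in \cite{GM12}.

\begin{proof}[Proof of Corollary~\ref{cor:hilbert}]
The derivatives of a solution satisfy $\dive(D^2\Lh(\nabla u)\nabla\partial_ju)=0$. The first assertion follows from Theorem~\ref{thm:main}(i) by the usual bootstrap.

For the second, let $f=\Lh$ be given by Theorem~\ref{thm:main}(ii). Since $\pc>2$, its Hessian is locally H\"older continuous. As $d\geq2$, the hyperplane of symmetric matrices orthogonal to $D^2f(0)$ has a basis $Q_1,\dots,Q_n$ of invertible matrices. Let $u_i=\varepsilon v_i$ solve $\dive Df(\nabla u_i)=0$ in the unit ball, with boundary values $\frac\varepsilon2Q_ix\cdot x$.

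The function $v_i$ solves the equation with flux $\varepsilon^{-1}(Df(\varepsilon\xi)-Df(0))$, whose derivative is $D^2f(\varepsilon\xi)$. As $\varepsilon\to0$, it is therefore bounded in $H^1$ and locally in some $C^{2,\beta}$. Every limit solves $\dive(D^2f(0)\nabla v)=0$ with the same boundary values. Hence $v_i\to\frac12Q_ix\cdot x$ in $C^2_{\mathrm{loc}}$.

Fix a small $\varepsilon$. Each $\nabla u_i$ then maps $B_{1/2}(0)$ diffeomorphically onto a neighbourhood of $0$. On a ball $U$ about $0$, the matrices
\[
 H_i\coloneqq D^2u_i\circ(\nabla u_i)^{-1}\qquad(i=1,\dots,n)
\]
are linearly independent. By the equation, they are orthogonal to $D^2f$ at each point of $U$.

Suppose that every $u_i$ lies in $\Lip^{s_i}_{\mathrm{loc}}$ for some $s_i>\pc$. Choose a non-integer $s$ with $\pc<s\leq\min_is_i$. Then $H_i\in\Lip^{s-2}_{\mathrm{loc}}(U)$, and the same holds for their common unit normal $A\coloneqq D^2f/|D^2f|$. Put $w\coloneqq Ae_1$ and $z\coloneqq(A_{22},-A_{12},0,\dots,0)$. We have $z\cdot w=A_{11}A_{22}-A_{12}^2>0$. Therefore
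\[
 S\coloneqq I-\frac{w\otimes w}{|w|^2}+\frac{z\otimes z}{z\cdot w}
\]
is positive definite, lies in $\Lip^{s-2}_{\mathrm{loc}}(U)$, and satisfies $Sw=z$. It follows that
\[
 S\,D\partial_1f=(\partial_2\partial_2f,-\partial_1\partial_2f,0,\dots,0),
\]
which is divergence-free. The Schauder estimate gives $\partial_1f\in\Lip^{s-1}_{\mathrm{loc}}(U)$. Hence $D^2f=(\partial_1^2f/A_{11})A\in\Lip^{s-2}_{\mathrm{loc}}(U)$, contrary to the choice of $f$. So one of the $u_i$ is the desired solution.
\end{proof}

\section{Homogenisation of Algebraically Mixing Media}\label{sec:mix}

The medium of Theorem~\ref{thm:main}(ii) is ergodic but not mixing. We now give explicit mixing examples, built from the inclusions of Example~\ref{ex:radial} with heavy-tailed radii. A medium is \textbf{mixing with exponent $\beta>0$} if there is $C$ such that
\[
 |\Prob(E\cap E')-\Prob(E)\Prob(E')|\leq C\,(1+r^{-1}\diam U)^d\,r^{-\beta}
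\]
for all $r\geq1$, all $U,U'\subseteq\R^d$ at distance at least $r$, and all events $E$ and $E'$ determined by the restrictions of the medium to $U$ and $U'$.

\begin{theorem}\label{thm:mixing}
Let $d\geq2$, $\beta>0$ and $s>(d+\beta)K/(K-1)$. There is a smooth medium, mixing with exponent $\beta$, such that $\Lh$ is not of class $\Lip^s$ in any neighbourhood of $0$.
\end{theorem}

\begin{proof}
Choose $K_0\in(1,K)$ such that, with $\vartheta\coloneqq1-1/K_0$, the number $\sigma\coloneqq(d+\beta)/\vartheta$ is less than $s$ and not an integer. Note that $\sigma>2$.

For $R\in\{4,8,16,\dots\}$, choose a smooth $\gamma_R\colon(0,\infty)\to[1/K_0,1]$ that equals $1$ outside $(1/2,R)$ and $1/K_0$ on $[1,R/2]$, with derivatives bounded uniformly in $R$. Let $a_R$ and $u_R$ be given by Example~\ref{ex:radial}(a) with $\xi=e_1$. Then $K_0^{-1}\leq a_R\leq K_0$, and each derivative of $a_R$ is bounded uniformly in $R$. By \eqref{eq:radial},
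\begin{equation}\label{eq:profile}
 |\nabla u_R(x)|\asymp\bigl(R/\max\{|x|,1\}\bigr)^\vartheta\qquad(|x|<R).
\end{equation}
Here $\asymp$ denotes two-sided bounds with constants independent of the variables.

For each $R$, place balls of radius $R$ at the points of an independent Poisson process of intensity $R^{-d-\beta}$. Almost surely, every bounded set meets finitely many balls. Following Mat\'ern's hard-core construction, keep a ball if it meets no other ball of at least the same radius. The kept balls are disjoint. Given its centre and radius $R$, a ball is kept with probability
\[
 \exp\Bigl(-\sum_{R'\geq R}(R')^{-d-\beta}|B_{R+R'}|\Bigr)\geq c>0 .
\]
So the kept balls of radius $R$ have intensity comparable to $R^{-d-\beta}$. Put $a\coloneqq a_R(\cdot-y)$ on each kept ball $B_R(y)$, and $a\coloneqq I$ elsewhere. With the constant $b\coloneqq(K-K_0)^{1/2}$, define
\[
 L(x,\xi)\coloneqq\tfrac12a(x)\xi\cdot\xi+\Psi(b\xi).
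\]
This field satisfies \eqref{eq:ell}, and all $[L]_{\alpha,j}$ are finite. It is defined over the ergodic system of the Poisson processes, so it is a smooth medium.

The restriction of $L$ to $U$ is determined by the Poisson balls $B_R(y)$ whose centre lies within distance $3R$ of $U$. A ball that is relevant in this sense for both $U$ and $U'$ has $6R\geq r$. The expected number of such balls is at most
\[
 C\sum_{R\geq r/6}R^{-d-\beta}(R+\diam U)^d\leq C(1+r^{-1}\diam U)^dr^{-\beta}.
\]
After these balls are deleted, the two restrictions are independent. This proves the mixing estimate.

Consider the field equal to $\nabla u_R(\cdot-y)$ on each kept ball and to $e_1$ elsewhere. Its difference from $e_1$ is a sum over $R$ of gradients of bounded stationary functions with disjoint supports. The sum converges in $L^2(\Omega)^d$, since $\int_{B_R}|\nabla u_R|^2\leq CR^d$. The product of the field with $a$ is divergence-free. Hence the field is $P_ae_1$.

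Let $\lambda$ be large. By \eqref{eq:profile}, the set $\{|\nabla u_R|>\lambda\}$ is empty unless $R\geq c\lambda^{1/\vartheta}$, and its measure is at most $CR^d\lambda^{-d/\vartheta}$. For $R\geq C\lambda^{1/\vartheta}$, its measure is also at least $cR^d\lambda^{-d/\vartheta}$. Summing over $R$ with the intensities above, we find
\[
 \Prob(|P_ae_1|>\lambda)\asymp\lambda^{-(d+\beta)/\vartheta}=\lambda^{-\sigma}\qquad(\lambda\to\infty).
\]
Since $\Psi(y)\leq C\min\{|y|^2,|y|^{\sigma+1}\}$, Lemma~\ref{lem:detect} now gives
\[
 \Lh(te_1)-\tfrac12t^2\,\overline ae_1\cdot e_1\asymp t^\sigma\qquad(t\downarrow0).
\]
If $\Lh$ were of class $\Lip^s$ near $0$, the left-hand side would be a polynomial in $t$ up to an error $O(t^s)$. This is impossible, because $\sigma<s$ and $\sigma\notin\N$.
\end{proof}

\section{Conclusion}\label{sec:con}

We identified the optimal smoothness of homogenised Lagrangians, and of their minimisers, in stationary ergodic media. It is the integrability threshold $\pc$ of linear correctors, and smoothness of the medium in the space variable does not raise it. In the plane the threshold is $2K/(K-1)$, and every exponent of the H\"older scale is decided. For $d\geq3$, the value of $\pc$ and the behaviour at $s=\pc$ are not determined here. A weak type bound \eqref{eq:adm} with $p=p_K$ would, by Theorem~\ref{thm:main}, extend Theorem~\ref{thm:plane} unchanged to those dimensions.

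\end{document}
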